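\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Finitely presented Golod groups]{On finitely presented Golod groups and $p$-conjugacy separable fibre products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every $d\in\N$ we construct an infinite finitely presented residually finite $p$-group in which all $d$-generated subgroups are finite. In particular, there are finitely presented Engel groups that are not nilpotent, and finitely presented groups with arbitrarily large finite Tarski numbers. The groups come from infinite dimensional quadratic algebras in which any $d$ elements without constant term generate a nilpotent subalgebra. We build such algebras over every field.

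By a criterion of Minasyan, it follows that for each prime $p$ there is a finitely generated $p$-conjugacy separable full subdirect product of infinite index in a direct product of two free groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. A group is a \emph{$p$-group} if the order of each of its elements is a power of $p$. A group is \emph{$p$-conjugacy separable} if any two non-conjugate elements remain non-conjugate in some quotient which is a finite $p$-group.

Minasyan \cite[Cor.~1.7]{Min} discovered that fibre products link these two notions. A full subdirect product $G\leqslant F_1\times F_2$ of non-abelian free groups is $p$-conjugacy separable if and only if $F_1/(G\cap F_1)$ is a residually finite $p$-group. He deduced \cite[Cor.~1.8]{Min} that, for a given $p$, a finitely generated example of infinite index exists precisely when there is an infinite finitely presented residually finite $p$-group. The existence of such groups was a long-standing problem of Burnside type.

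The finitely generated case goes back to Golod \cite{Golod1,Golod2}, whose theorem is much stronger than a solution of the general Burnside problem. For every $d\in\N$ he constructed
\begin{itemize}
\item over any field, a finitely generated infinite dimensional algebra in which all $d$-generated subalgebras are nilpotent;
\item for any prime $p$, a finitely generated infinite residually finite $p$-group in which all $d$-generated subgroups are finite.
\end{itemize}
His method imposes infinitely many relations. Ol'shanskii and Sapir \cite{OS} found finitely presented non-amenable torsion-by-cyclic groups, but the finitely presented Burnside problem itself was settled only recently. The preprint \cite{OAI} of OpenAI constructs an infinite finitely presented periodic group and an infinite dimensional finitely presented nil algebra over $\mathbb F_2$. As far as we are aware, this work uses Steinberg groups over a self-simulating algebra, and it has been refined to give a residually finite $2$-group. We claim no priority for that general strategy, or for the existence of an infinite finitely presented residually finite $2$-group. No result of \cite{OAI} is used below.

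In this paper we show that both of the above statements of Golod hold for finitely presented objects, for all $d$, all primes and all fields.

\begin{thm}\label{thm:groups}
For every prime $p$ and every $d\in\N$ there exists an infinite finitely presented residually finite $p$-group $P$ in which every $d$-generated subgroup is finite.

Moreover, $P$ has Kazhdan's property \textup{(T)}, and there is a chain $P=P_1\geqslant P_2\geqslant\dots$ of finite index normal subgroups, with trivial intersection, such that any $d^e$ elements of $P_e$ generate a finite subgroup.
\end{thm}

Theorem \ref{thm:groups} is based on the following result about algebras.

\begin{thm}\label{thm:algebras}
For every field $\K$ and every $d\in\N$ there exists an infinite dimensional graded algebra $R=\K\oplus R_1\oplus R_2\oplus\dots$, given by finitely many generators of degree $1$ and finitely many relations of the forms $xy=0$ and $xy=\pm x'y'$, with the following property. For all $n,e\in\N$, any $d^e$ matrices from $M_n(R_{\ge e})$ generate a nilpotent \textup{(}non-unital\textup{)} subalgebra.
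\end{thm}

Already for $d=n=e=1$ this gives a negative answer to the finitely presented Kurosh problem over an arbitrary field, including fields of characteristic zero.

Our first application shows that the equivalent statements of \cite[Cor.~1.8]{Min} are true for every prime.

\begin{cor}\label{cor:fibre}
For every prime $p$ and every $d\in\N$ there are a non-abelian free group $F$ of finite rank and a finitely generated $p$-conjugacy separable full subdirect product $G\leqslant F\times F$ of infinite index, such that $|H:H\cap G|<\infty$ for every $d$-generated subgroup $H\leqslant F\times F$.
\end{cor}

The next two applications need $d>1$. Recall that a group is \emph{Engel} if for any two elements $x,y$ some commutator $[x,y,\dots,y]$ is trivial. Golod's groups are the classical examples of finitely generated Engel groups that are not nilpotent.

\begin{cor}\label{cor:Engel}
There exists a finitely presented residually finite Engel group which is not nilpotent.
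\end{cor}

The \emph{Tarski number} of a non-amenable group is the least number of pieces in a paradoxical decomposition of it. Golod--Shafarevich groups show that these numbers are unbounded for finitely generated groups (see Ershov, Golan and Sapir \cite{EGS}).

\begin{cor}\label{cor:Tarski}
The Tarski numbers of finitely presented residually finite non-amenable groups are unbounded.
\end{cor}

Let us outline the proofs. In Section \ref{sec:constr} we build a sequence of quadratic algebras $R(j)$ such that the relations of $R(j)$ run a machine which imposes the relations of $R(j+1)$ on long blocks of letters. The use of the recursion theorem for this purpose is borrowed from the self-simulating cellular automata and tilings of G\'acs \cite{Gacs} and Durand, Romashchenko and Shen \cite{DRS}. In our version the letters carry strings of data. At each level a small part of the data is made to anticommute, and all the rest is passed on to the next level.

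Consequently, a positive proportion of the data survives through all levels. In Section~\ref{sec:nil} we show that a subalgebra with few generators cannot supply enough linearly independent data to fill the anticommuting places, so its long products vanish for the same reason that a finite dimensional algebra satisfies a Capelli identity.

The group $P$ has finite index in the Steinberg group $\St_5(R)$, which is a central extension of a matrix group by a subgroup of $K_2(R)$. In Section \ref{sec:K2} we use the self-similarity of $R$ again, to prove that $K_2(R)$ is a $p$-group detected by the finite quotients of $R$. The group theoretic results are deduced in Section \ref{sec:groups}.

\section{Background}\label{sec:background}

\subsection{Notation}
All rings are associative. Rings and their homomorphisms are unital unless we say otherwise. A \emph{graded algebra} over a field $\K$ is an algebra $A=\bigoplus_{m\ge0}A_m$ with $A_0=\K$ and $A_mA_{m'}\subseteq A_{m+m'}$. We write $A_{\ge m}=\bigoplus_{m'\ge m}A_{m'}$. A matrix over $A$ is \emph{homogeneous of degree $m$} if all its entries lie in $A_m$.

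\subsection{Steinberg groups}
For a ring $\Lambda$ and $n\ge3$, the \emph{Steinberg group} $\St_n(\Lambda)$ is generated by elements $x_{ab}(y)$, where $y\in\Lambda$ and $a\ne b$ belong to $\{1,\dots,n\}$, subject to the relations
\begin{gather*}
x_{ab}(y)x_{ab}(y')=x_{ab}(y+y'),\qquad [x_{ab}(y),x_{bc}(y')]=x_{ac}(yy')\ \text{ if }a\ne c,\\
[x_{ab}(y),x_{a'b'}(y')]=1\ \text{ if } b\ne a' \text{ and } a\ne b'.
\end{gather*}
The same presentation with a countably infinite set of indices defines $\St(\Lambda)$. This group maps onto the group $E(\Lambda)$ generated by the elementary matrices, and the kernel is $K_2(\Lambda)$. We will use the following known facts.

\begin{lemma}\label{lem:known}
Let $\Lambda$ be a ring.
\begin{itemize}
\item[(i)] $K_2(\Lambda)\cong H_2(E(\Lambda),\Z)$ is central in $\St(\Lambda)$, and $K_2(\Fp)$ is trivial \cite[\S\S5, 9]{Milnor}.
\item[(ii)] For any linear order on the indices, the subgroup of $\St(\Lambda)$ generated by all $x_{ab}(y)$ with $a<b$ maps injectively to $E(\Lambda)$ \cite[Lemma 9.14]{Milnor}.
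\item[(iii)] If $\Lambda$ is a local ring, then $\St_5(\Lambda)\to\St(\Lambda)$ is injective \cite{vdK,ST}.
\item[(iv)] If $\Lambda$ is a finitely presented ring, then $\St_5(\Lambda)$ is finitely presented \cite[Thm.~3]{KM} and has property \textup{(T)} \cite[Thm.~6.2]{EJ}.
\end{itemize}
\end{lemma}

A ring homomorphism $\varphi:A\to M_r(\Lambda)$ gives rise to a homomorphism $\St(A)\to\St(\Lambda)$,
\begin{equation}\label{eq:induced}
x_{ab}(y)\mapsto\prod_{\alpha,\beta=1}^r x_{(a,\alpha),(b,\beta)}\bigl(\varphi(y)_{\alpha\beta}\bigr),
\end{equation}
in which the factors commute. Its restriction $\varphi_*:K_2(A)\to K_2(\Lambda)$ is the map induced by the corresponding exact functor between the categories of finitely generated projective modules. Hence $\varphi_*$ does not change when $\varphi$ is conjugated by an element of $\GL_r(\Lambda)$. If $\varphi$ is block triangular, then $\varphi_*$ is the sum of the maps induced by the diagonal blocks, by Quillen's additivity theorem \cite[\S3]{Quillen}.

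\subsection{Four lemmas about $K_2$}
In this subsection all algebras are over $\Fp$. The first three lemmas are standard.

\begin{lemma}\label{lem:finite}
If $A$ is a finite graded algebra, then $K_2(A)$ is a $p$-group and $\St_5(A)$ is finite.
\end{lemma}

\begin{proof}
The kernel of $E(A)\to E(\Fp)$ is a locally finite $p$-group. By the Lyndon--Hochschild--Serre spectral sequence, $H_2(E(A),\Z[1/p])\cong H_2(E(\Fp),\Z[1/p])=0$, which proves the first claim. The kernel of $\St_5(A)\to\GL_5(A)$ has finite index in a finitely generated group, and it embeds in the abelian $p$-group $K_2(A)$ by Lemma \ref{lem:known}.(iii). So it is finite.
\end{proof}

\begin{lemma}\label{lem:square}
Let $\fa$ be a proper ideal of an algebra $A$. If $z\in K_2(A)$ has trivial image in $K_2(A/\fa^2)$, then $z$ belongs to the image of $K_2(\Fp\oplus\fa)$.
\end{lemma}

\begin{proof}
The element $z$ is a product of conjugates $gx_{ab}(yy')g^{-1}$, where $g\in\St(A)$ and $y,y'\in\fa$. Choose an index $c\ne a,b$ that does not occur in some word representing $g$. Then $x_{ab}(yy')=[x_{ac}(y),x_{cb}(y')]$. By the Steinberg relations, $g$ normalizes each of the subgroups $\langle x_{a'c}(\fa)\mid a'\ne c\rangle$ and $\langle x_{cb'}(\fa)\mid b'\ne c\rangle$. Thus $z$ is the image of an element of $\St(\Fp\oplus\fa)$. The matrix of this element is trivial because $\Fp\oplus\fa\subseteq A$.
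\end{proof}

If $\varphi,\varphi'$ are non-unital homomorphisms from an ideal $\fa$ to matrix algebras over $\Lambda$, we will write $\varphi\sim\varphi'$ when their unital extensions induce the same map $K_2(\Fp\oplus\fa)\to K_2(\Lambda)$.

\begin{lemma}\label{lem:swap}
Suppose that $Y$ is an $s\times r$ matrix over $\Lambda$, and $\psi$ is a linear map from $\fa$ to the $r\times s$ matrices over $\Lambda$, such that $\psi(xy)=\psi(x)Y\psi(y)$ for all $x,y\in\fa$. Then $\psi Y\sim Y\psi$.
\end{lemma}

\begin{proof}
The maps
\[x\mapsto\begin{pmatrix}\psi(x)Y&\psi(x)\\0&0\end{pmatrix}\quad\text{and}\quad x\mapsto\begin{pmatrix}0&\psi(x)\\0&Y\psi(x)\end{pmatrix}\]
are homomorphisms, and they are conjugate by $\left(\begin{smallmatrix}1&0\\Y&1\end{smallmatrix}\right)$. Now apply additivity. The zero diagonal blocks contribute maps that factor through $K_2(\Fp)$, which is trivial.
\end{proof}

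The last lemma is a version of the vanishing of high transfers on Nil groups, which goes back to Farrell \cite{Farrell}. We give a direct proof in the form that we need.

\begin{lemma}\label{lem:cyclic}
Let $A$ be a graded algebra and let $z\in K_2(A)$. The following holds for all sufficiently large $D\in\N$. Suppose that $\varphi:A\to M_r(\Lambda)$ is an algebra homomorphism, and $\omega:\{1,\dots,r\}\to\Z/D\Z$ is a function such that, for homogeneous $y$, one has $\varphi(y)_{\alpha\beta}=0$ unless $\omega(\beta)=\omega(\alpha)+\deg y$. Then $\varphi_*(z)$ is trivial.
\end{lemma}

\begin{proof}
Since $z$ has trivial image in $\St(\Fp)$, we can write $z=\prod_{s=1}^t g_sx_{a_sb_s}(y_s)g_s^{-1}$, where $g_s\in\St(\Fp)$ and $y_s$ is homogeneous of degree $m_s\ge1$. Put $\delta=\max_s m_s$ and $h=\lfloor D/2\rfloor$, and assume that $h>(2t+1)\delta$.

Call $\omega(\alpha)$ the \emph{phase} of the index $(a,\alpha)$. For distinct $i,i'\in\Z/D\Z$ let $U_{i,i'}\leqslant\St(\Lambda)$ be generated by all $x_{\lambda\mu}(y)$ where $\lambda$ has phase $i$ and $\mu$ has phase $i'$. This subgroup is normalized by the image of $\St(\Fp)$ under \eqref{eq:induced}. Hence the $s$-th factor of $z$ maps to a product of pairwise commuting elements $y_{s,i}\in U_{i,i+m_s}$, $i\in\Z/D\Z$. Moreover, $y_{s,i}$ commutes with $y_{s',i'}$ whenever the distance from $i$ to $i'$ around the circle $\Z/D\Z$ exceeds $\delta$.

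Say that $y_{s,i}$ is \emph{inner} if $s\delta\le i\le h-s\delta$, and \emph{outer} otherwise. An inner element $y_{s,i}$ commutes with all outer elements $y_{s',i'}$ with $s'\le s$. Therefore $\varphi_*(z)=z_1z_2$, where $z_1$ is a product of inner elements and $z_2$ is a product of outer ones.

For an arc $I\subset\Z/D\Z$, let $U_I$ be generated by all $U_{i,i'}$ such that $i$ precedes $i'$ in $I$. By Lemma \ref{lem:known}.(ii), $U_I$ maps isomorphically onto the group of matrices $1+X$, where $X$ has finite support and $X_{\lambda\mu}=0$ unless the phase of $\lambda$ precedes the phase of $\mu$ in $I$. We have $z_1\in U_{I_1}$ and $z_2\in U_{I_2}$, where
\[I_1=[0,h]\quad\text{and}\quad I_2=[h-t\delta,\,D+(t+1)\delta].\]
The intersection $I_1\cap I_2$ consists of the arcs $I'=[0,(t+1)\delta]$ and $I''=[h-t\delta,h]$, which occur in opposite orders in $I_1$ and in $I_2$. The elements $z_1$ and $z_2^{-1}$ have the same matrix, so it is the matrix of some $g\in U_{I'}U_{I''}\subseteq U_{I_1}\cap U_{I_2}$. Thus $z_1=g=z_2^{-1}$.
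\end{proof}

\section{A self-simulating sequence of algebras}\label{sec:constr}

In this section and the next one, $\K$ is an arbitrary field.

\subsection{Parameters and controllers}
For $j\ge3$ put $N_j=2^j$. Define $L_j$ and $\ell_j$ recursively: $L_3=1$, the number $\ell_j$ is the least positive integer with $\ell_j2^{\ell_j}\ge L_j$, and
\[L_{j+1}=N_jL_j-\ell_j2^{\ell_j}.\]
Then
\begin{equation}\label{eq:params}
L_j\le\ell_j2^{\ell_j}\le4L_j\quad\text{and}\quad(N_j-4)L_j\le L_{j+1}\le N_jL_j.
\end{equation}
In particular, $8^j\le L_j\le2^{j^2}$ for all large $j$, and $\ell_j\to\infty$. All of these numbers can be computed in time polynomial in $j$. When $j$ is fixed, we will write $N$, $L$, $\ell$ for $N_j$, $L_j$, $\ell_j$.

Let $\Gamma=\{0,1,\square\}$, where $\square$ is the blank. A \emph{row} of level $j$ consists of $2N$ cells, numbered $0,\dots,2N-1$. Each cell contains a \emph{tape symbol} from $\Gamma$ and a string of $L$ \emph{data bits}.

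\begin{defn}
A \emph{controller} of level $j$ consists of a finite set $Q$ of states, a subset of initial states, and a transition function. To each state $q$, cell number $i$ and tape symbol $\gamma$, this function assigns
\begin{itemize}
\item a direction $\delta=\pm1$, with $0\le i+\delta<2N$, and an address $a\in\{1,\dots,L\}$;
\item for each bit $u$, a coefficient $\e\in\{0,1,-1\}$, a state $q'$, a tape symbol $\gamma'$ and a bit $u'$.
\end{itemize}
\end{defn}

In one step, a head in state $q$ at cell $i$ reads the tape symbol $\gamma$ and the $a$-th data bit $u$ of this cell. It replaces them with $\gamma'$ and $u'$, emits $\e$, and moves to cell $i+\delta$ in state $q'$. A \emph{run} consists of exactly $4^j$ steps, starting at cell $0$ in an initial state. The \emph{coefficient} of the run is the product of the emitted coefficients.

\subsection{The algebra of a controller}
Given a controller of level $j$, we define a directed graph. Its vertices are the elements of $\Z/N\Z$ and additional vertices $\lambda_i,\rho_i$, for $0<i<2N$. We also put $\lambda_0=\rho_{2N}=0\in\Z/N\Z$. The edges will be called \emph{symbols}. For each $\gamma\in\Gamma$ they are as follows:
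\[
\begin{array}{lll}
\mathsf I(i,\gamma): & i\to i+1, & i\in\Z/N\Z;\\
\mathsf L(i,\gamma): & \lambda_i\to\lambda_{i+1}, & 0\le i\le2N-2;\\
\mathsf R(i,\gamma): & \rho_i\to\rho_{i+1}, & 1\le i\le2N-1;\\
\mathsf W(i,\gamma,q,t): & \lambda_i\to\rho_{i+1}, & 0\le i\le2N-1,\ q\in Q,\ 1\le t\le4^j;\\
\mathsf F(i,\gamma): & \lambda_i\to\rho_{i+1}, & 0\le i\le2N-2;\\
\mathsf C(i,\gamma): & \lambda_i\to(i+1)\bmod N, & 1\le i\le2N-1.
\end{array}
\]
Here $\mathsf I$ stands for an idle cell, and $\mathsf L$, $\mathsf R$ stand for cells to the left and to the right of a head. The other symbols are \emph{heads}. A working head $\mathsf W$ has $t$ steps left. Afterwards it travels to the right end of the row as $\mathsf F$, and then returns as $\mathsf C$, making the cells idle. We adopt the conventions
\[\mathsf W(i,\gamma,q,0)=\mathsf F(i,\gamma),\quad \mathsf F(2N-1,\gamma)=\mathsf C(2N-1,\gamma),\quad \mathsf C(0,\gamma)=\mathsf I(0,\gamma),\]
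which agree with the endpoints listed above.

A \emph{letter} of level $j$ is a symbol together with a string of $L$ data bits. A word is a \emph{path} if its symbols form a directed path in the graph. The \emph{moves} are the following substitutions:
\begin{align*}
\mathsf W(i,\gamma,q,t)\,\mathsf R(i+1,\eta)&\to\e\,\mathsf L(i,\gamma')\,\mathsf W(i+1,\eta,q',t-1)&&\text{if }\delta=1,\\
\mathsf L(i-1,\eta)\,\mathsf W(i,\gamma,q,t)&\to\e\,\mathsf W(i-1,\eta,q',t-1)\,\mathsf R(i,\gamma')&&\text{if }\delta=-1,\\
\mathsf F(i,\gamma)\,\mathsf R(i+1,\eta)&\to\mathsf L(i,\gamma)\,\mathsf F(i+1,\eta),\\
\mathsf L(i-1,\eta)\,\mathsf C(i,\gamma)&\to\mathsf C(i-1,\eta)\,\mathsf I(i,\gamma).
\end{align*}
The data strings, which we have suppressed, are arbitrary and stay in their places. In the first two moves $\delta,\e,q',\gamma'$ are given by the controller, and the addressed bit $u$ of cell $i$ becomes $u'$. No other data bit changes. For each initial state $q$ we also have the \emph{starting relations}
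\begin{equation}\label{eq:start}
\mathsf W(0,\gamma,q,4^j)\,\mathsf R(1,\eta)=\mathsf F(0,\gamma)\,\mathsf R(1,\eta),
\end{equation}
with the same data on both sides.

\begin{defn}
The \emph{algebra of the controller} is the graded $\K$-algebra generated by the letters, each of degree $1$, subject to the following relations: $xy=0$ whenever the two-letter word $xy$ is not a path; the moves, read as equalities; and the starting relations.
\end{defn}

Observe that the moves and the starting relations preserve the endpoints of paths.

For a two-letter word $w$, put $f_1(w)=f_2(w)=0$ if $w$ is not a path. If $w$ is the left-hand side of a move, let $f_1(w)$ be its right-hand side. Define $f_2(w)$ in the same way using \eqref{eq:start}. In all remaining cases put $f_s(w)=w$. The defining relations then say that $w=f_1(w)=f_2(w)$.

Once the two symbols of $w$ are fixed, the action of $f_s$ is described by an \emph{instruction}. This consists of the address of one of the $2L$ data bits and, for each value of that bit, a coefficient, a new value and two new symbols.

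\subsection{Choosing the controllers}
A \emph{block} is a path of length $N$ from $0$ to $0$ all of whose symbols are idle. Thus a row is the same thing as a pair of blocks. The \emph{tape} of a block is its string of $N$ tape symbols. The first $\ell2^\ell$ of its $NL$ data bits form its \emph{zone}, which we divide into $2^\ell$ consecutive \emph{chunks} of $\ell$ bits. The remaining $L_{j+1}$ bits form its \emph{cargo}.

Suppose that the symbols of level $j+1$ have been assigned distinct binary codes of length $(j+1)^3\le N_j$. We say that a block of level $j$ \emph{encodes} a letter $x$ of level $j+1$ if its tape is the code of the symbol of $x$ followed by blanks, and its cargo is the data string of $x$. The zone can be arbitrary.

\begin{prop}\label{prop:controllers}
There exist $j_*\in\N$, and controllers and codes for all levels $j\ge j_*$, such that the controller of level $j$ has exactly the following initial states.
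\begin{itemize}
\item[(a)] Two states $q_s$, $s=1,2$. If the two blocks of a row encode letters $x,y$ with $f_s(xy)=\e x'y'$, where $\e=\pm1$, then the run from $q_s$ has coefficient $\e$, preserves both zones, and produces blocks encoding $x',y'$. On all other rows its coefficient is $0$.
\item[(b)] States $q_{b,\mu,\nu}$, where $b\in\{1,2\}$ and $1\le\mu<\nu\le2^\ell$. If the chunks with numbers $\mu,\nu$ in the $b$-th block are equal, then the run from $q_{b,\mu,\nu}$ has coefficient $0$. Otherwise it has coefficient $-1$, interchanges these chunks and changes nothing else.
\end{itemize}
\end{prop}

\begin{proof}
Let $M$ be any Turing machine with one one-sided tape over $\Gamma$. For each large $j$ we define a controller $\mathcal C(M,j)$. Its states consist of a state of $M$ and $O(j^2)$ further bits, with an absolute implied constant. This memory suffices for a bounded number of cell numbers and addresses of data bits.

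When started in $q_{b,\mu,\nu}$, the controller compares the two chunks bit by bit. It emits $0$ if they are equal, and otherwise it emits $-1$ once and exchanges them bit by bit. When started in $q_s$, it does the following.
\begin{enumerate}
\item It checks that the tape of each block consists of $(j+1)^3$ binary digits followed by blanks, and emits $0$ if this fails.
\item It rewrites the tape of the row so that it contains only an input for $M$. This input consists of $j+1$ in unary, the number $s$, and the two binary strings.
\item It imitates $M$ on the tape of the row until $M$ halts.
\item It interprets the output as an instruction of level $j+1$. It loads the address into its memory, reads and overwrites the corresponding bit of the two cargos, and emits the prescribed coefficient.
\item It copies the two prescribed codes to the beginnings of the two blocks, and erases the rest of the tape.
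\end{enumerate}
All other steps of these procedures emit $1$. Having finished, the head moves to and fro, emitting $1$ and changing nothing. Transitions not covered by this description, such as those where $M$ would leave the row, are given coefficient $0$.

This definition does not use any property of $M$. To evaluate one transition of $\mathcal C(M,j)$ one needs at most one look-up in the table of $M$ and some arithmetic with numbers of $O(j^2)$ bits. If $j$ is large compared with the size of $M$, we can encode each symbol in $j^3$ bits by listing its components.

Hence there is a polynomial time algorithm with the following behaviour. Its input is a description of $M$, a sufficiently large $j$ in unary, $s\in\{1,2\}$, and two binary strings of length $j^3$. Its output is the instruction by which $f_s$ acts on the corresponding symbols for $\mathcal C(M,j)$. If one of the strings is not a code, it outputs an instruction with both coefficients zero.

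By the recursion theorem \cite[\S6.1]{Sipser}, there is a machine $M$ that first adds its own description to its input and then performs this algorithm. Its running time is polynomial in $j$. For this $M$ and all large $j$, step (3) stays inside the row. Each of the procedures above then takes at most $N_j$ times a polynomial in $j$ steps, so it is completed within $N_j^2=4^j$ steps. The controllers $\mathcal C(M,j)$ are therefore as required.
\end{proof}

We fix these controllers from now on, and let $R(j)$, $j\ge j_*$, denote their algebras.

\subsection{The structure of $R(j)$}
For a block $B$, put $\sgn(B)=0$ if two of its chunks are equal. Otherwise the chunks run through all binary strings of length $\ell$, and we let $\sgn(B)$ be the sign of the permutation that sorts them lexicographically. Put $\pi(B)=\sgn(B)x$ if $B$ encodes a letter $x$, and $\pi(B)=0$ if it encodes no letter. For a letter $x$ of level $j+1$, let $\iota(x)$ be the block encoding $x$ whose chunks are distinct and sorted.

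\begin{prop}\label{prop:structure}
Let $R=R(j)$, and let $S\subseteq R$ be the unital subalgebra generated by the blocks.
\begin{itemize}
\item[(i)] The above maps extend to homomorphisms $\iota:R(j+1)\to S$ and $\pi:S\to R(j+1)$. The composition $\pi\iota$ is the identity, and $\iota\pi$ fixes every product of at least two blocks.
\item[(ii)] There are words $u_1=1,u_2,\dots,u_r$ and $v_1=1,v_2,\dots,v_s$, of lengths less than $2N$, with the following properties. For $a,b>1$, the word $u_a$ is a path from a non-zero vertex to $0$, and $v_b$ is a path from $0$ to a non-zero vertex. The map
\[(y_{ab})\mapsto\sum_{a,b}u_ay_{ab}v_b,\]
from the $r\times s$ matrices over $S$ to $R$, is injective, and its image contains $R_{\ge2N}$.
\item[(iii)] The span of $1$ and the paths starting at $0$ is $\bigoplus_bSv_b$. The span of $1$ and the paths from $0$ to $0$ is $S$.
\end{itemize}
\end{prop}

\begin{proof}
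Call a non-empty path from $0$ to $0$ a \emph{unit} if it does not visit $0$ in between. By inspection of the graph, a unit has length $N$ or $2N$. It is either a block, or it contains exactly one head and admits a move. Every path of length at least $2N$ visits $0$.

Let $R^\circ$ be defined in the same way as $R$, but without the starting relations. We regard its relations as rewriting rules. Give the heads $\mathsf C(i,\gamma)$, $\mathsf F(i,\gamma)$ and $\mathsf W(i,\gamma,q,t)$ the weights $i$, $4N-2-i$ and $4N+t$, respectively. Every move decreases the total weight, so rewriting terminates.

The left-hand sides of two different moves cannot overlap. Indeed, a head determines the side on which its move takes place, a letter of type $\mathsf L$ can only be moved together with its right neighbour, and a letter of type $\mathsf R$ only with its left neighbour. Since moves preserve endpoints, a word which is not a path always reduces to $0$. By the diamond lemma \cite{Bergman}, $1$ and the irreducible paths form a basis of $R^\circ$.

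Let $U$ be spanned by $1$ and the irreducible paths that visit $0$ exactly once, at their end. Let $V$ be spanned by $1$ and the irreducible paths that visit $0$ exactly once, at their beginning. The left-hand side of a move never has $0$ as its middle vertex, and an irreducible unit is a block. Therefore the blocks generate a free subalgebra $T\subseteq R^\circ$, and multiplication identifies $U\otimes T\otimes V$ with the span of $1$ and the paths visiting $0$.

The kernel of $R^\circ\to R$ is spanned by the products $w\zeta w'$, where $\zeta$ is the difference of the two sides of a relation \eqref{eq:start}, $w$ is empty or a path ending at $0$, and $w'$ is empty or a path starting at $\rho_2$. The words $w$ span $UT$. For $w'$ there are two cases.

If $|w'|<2N-2$, then $\zeta w'$ reduces to a combination of paths of length $i=|w'|+2$ from $0$ to $\rho_i$. Such paths cannot return to $0$, so $\zeta w'\in V$. Let $V_0\subseteq V$ be the span of all these elements.

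Otherwise $w'=w''w'''$, where $w''$ consists of $2N-2$ letters of type $\mathsf R$. The possible words $w'''$ span $TV$. In $R^\circ$ we have
\begin{equation}\label{eq:run}
\zeta w''=\e B_1'B_2'-B_1B_2,
\end{equation}
where $B_1B_2$ is the row recorded in $\zeta w''$, and the run from the given initial state turns it into $B_1'B_2'$ with coefficient $\e$. All rows and all initial states occur. Let $I$ be the ideal of $T$ generated by the elements \eqref{eq:run}.

We conclude that the kernel is $(U\otimes T\otimes V_0)+(U\otimes I\otimes V)$. So $S=T/I$, and the span in $R$ of $1$ and the paths visiting $0$ is $U\otimes S\otimes(V/V_0)$. Choose bases $(u_a)$ of $U$ and $(v_b)$ of $V/V_0$, consisting of $1$ and paths. This proves (ii), and (iii) follows by comparing endpoints.

To prove (i), first regard $\iota$ and $\pi$ as homomorphisms between free algebras. By Proposition~\ref{prop:controllers}, $\iota$ sends each defining relator $f_s(xy)-xy$ of $R(j+1)$ to an element \eqref{eq:run}, and $\pi$ sends each element \eqref{eq:run} to a scalar multiple of such a relator. So both maps descend to the quotients, and clearly $\pi\iota$ is the identity.

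Finally, consider a product of at least two blocks in $S$. By Proposition \ref{prop:controllers}, it vanishes if one of the blocks encodes no letter or has two equal chunks, and it changes sign when two chunks of one block are interchanged. Hence it is fixed by $\iota\pi$.
\end{proof}

\begin{cor}\label{cor:infinite}
The algebra $R(j)$ is infinite dimensional for every $j\ge j_*$.
\end{cor}

\begin{proof}
For each $J>j$ the maps $\iota$ embed $R(J)$ in $R(j)$, multiplying degrees by $N_j\cdots N_{J-1}$. The letters of $R(J)$ are non-zero, because its relations are quadratic.
\end{proof}

\section{Nilpotency of subalgebras with few generators}\label{sec:nil}

Fix $d\in\N$ and a large integer $j_0\ge\max\{j_*,8\}$. In this section we write
\[R=R(j_0),\quad L=L_{j_0},\quad \xi=2^{8-j_0},\quad D_j=N_{j_0}N_{j_0+1}\cdots N_{j-1},\]
and we let $c\le2^{j_0^3}$ be the number of symbols of level $j_0$. We choose $j_0$ so that $L_j\ge8^j$ for all $j\ge j_0$, and
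\begin{equation}\label{eq:choice}
(2dc)^{2/L}\,\xi^{-\xi}\,(1+8\xi)^2\le\sqrt2.
\end{equation}
This is possible because the left-hand side tends to $1$ as $j_0\to\infty$. By \eqref{eq:params},
\begin{equation}\label{eq:rate}
\tfrac12LD_j\le L_j\le LD_j\quad\text{for all }j\ge j_0.
\end{equation}
In other words, at least half of the data reaches every level.

\subsection{Exposing a zone}
Let $W=\K^2$, with a basis identified with $\{0,1\}$. Given a string $\sigma$ of $m$ symbols and a string $x$ of $mL$ bits, let $[\sigma,x]\in R_m$ denote the word with these symbols and data. We extend $x\mapsto[\sigma,x]$ to a linear map $W^{\otimes mL}\to R_m$.

An \emph{edit} is an operator on $W^{\otimes mL}$ which is a tensor product of operators on the factors, each being either the identity or one of the four $2\times2$ matrix units. Its \emph{support} is the set of positions carrying matrix units.

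\begin{lemma}\label{lem:expose}
Fix $J\ge j_0$, and put $\ell=\ell_J$ and $k=2^\ell$. If $m$ is sufficiently large, then for every string $\sigma$ of $m$ symbols the map $x\mapsto[\sigma,x]$ is a finite sum of linear maps $\Phi\circ E$ of the following kind. There are $\ell$-element sets $X_1,\dots,X_k\subseteq\{1,\dots,mL\}$, depending on the summand, such that
\begin{itemize}
\item[(i)] the smallest intervals $H_\mu\supseteq X_\mu$ are pairwise disjoint;
\item[(ii)] $\Phi$ is alternating in the $k$ factors $W^{\otimes X_\mu}$, each identified with $W^{\otimes\ell}$ using the order of positions;
\item[(iii)] $E$ is an edit whose support contains every $H_\mu\setminus X_\mu$ and has at most $\xi\ell k/2$ elements in $H_1\cup\dots\cup H_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Starting with the word $w_{j_0}=[\sigma,x]$, we perform the following procedure for $j=j_0,\dots,J$. If $w_j$ is not a path, we stop. Otherwise we write it as $u^{(j)}$, followed by units, followed by $v^{(j)}$, where $u^{(j)}$ and $v^{(j)}$ have lengths less than $2N_j$. We apply moves until the units have become blocks, stopping if a coefficient $0$ appears.

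If $j<J$, we then read the zones of all these blocks, and stop if $\pi$ vanishes on one of them. Otherwise let $w_{j+1}$ be the word that they encode. Its length is at least $|w_j|/N_j-4$, so for large $m$ there are at least two blocks at every stage. By Proposition \ref{prop:structure}.(i),
\[w_j=\pm u^{(j)}\iota(w_{j+1})v^{(j)}\quad\text{in }R(j).\]
At the last stage we obtain $w_J=\pm u^{(J)}B_1B_2\cdots v^{(J)}$, where the $B_i$ are blocks of level $J$. If the procedure stops earlier, then $[\sigma,x]=0$.

Throughout, we regard the data bits as staying in their original positions. The procedure inspects some of them, one at a time, and alters only inspected ones. Each of its decisions depends only on $\sigma$ and on the bits inspected so far. Hence $\{0,1\}^{mL}$ is partitioned into classes on which the procedure takes the same course, and each class consists of all strings with prescribed values on some set $\Omega$ of inspected positions.

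Consider a class on which the procedure does not stop. Let $E$ be the edit with support $\Omega$ that replaces the prescribed values by the final values. It annihilates all strings outside the class. Substituting the above identities into each other gives an expression with fixed symbols and a fixed sign. Let $\Phi(x')$ be its value when the data are taken from a string $x'$, and extend $\Phi$ linearly. Then $x\mapsto[\sigma,x]$ is the sum of the maps $\Phi\circ E$ over all such classes.

Let $X_\mu$ be the set of positions of the $\mu$-th chunk of $B_1$. Claim (i) is clear. The product $B_1B_2$ vanishes when two chunks of $B_1$ coincide and changes sign when they are interchanged, which gives (ii). A position in $H_\mu\setminus X_\mu$ belongs to a zone of level less than $J$, so it lies in $\Omega$.

It remains to count. By \eqref{eq:params}, the zone of $B_1$ lies in its first four letters. For $j<J$ these letters come from $4D_J/D_{j+1}$ consecutive blocks of level $j$. In each such block, stage $j$ inspects at most $4^j+4L_j\le5LD_j$ bits. Stage $J$ inspects at most $4^J\le2^{-j_0}LD_J$ bits of $B_1$. Using \eqref{eq:rate} and $L_J\le\ell k$, we see that the total is at most
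\[2^{-j_0}LD_J+\sum_{j\ge j_0}20\cdot2^{-j}LD_J=41\cdot2^{-j_0}LD_J\le82\cdot2^{-j_0}\ell k\le\xi\ell k/2.\qedhere\]
\end{proof}

\subsection{Long products vanish}

\begin{prop}\label{prop:nil}
Let $\mathcal A\subset M_n(R)$ be a finite set of homogeneous matrices of positive degrees, containing at most $d^e$ matrices of each degree $e$. Then all sufficiently long products of elements of $\mathcal A$ are zero.
\end{prop}

\begin{proof}
Let $h$ be the largest degree in $\mathcal A$. Lift the elements of $\mathcal A$ to homogeneous matrices over the free algebra on the letters. The number of sequences of elements of $\mathcal A$ of total degree $m'$ is at most $(2d)^{m'}$.

Take a large $J$, to be specified in terms of $n$ and $h$, and consider a product $a_1\cdots a_t$ whose degree $m$ is large enough for Lemma \ref{lem:expose}. Fix an entry of the lifted product and a string $\sigma$ of $m$ symbols. Let $y\in W^{\otimes mL}$ be the part of this entry with symbols $\sigma$. It is enough to prove that $\Phi(Ey)=0$ for each summand $\Phi\circ E$ given by the lemma.

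Call $\mu$ \emph{good} if the support of $E$ has at most $\xi\ell$ elements in $H_\mu$. By Lemma \ref{lem:expose}, at least $k/2$ indices are good, and $|H_\mu|\le2\ell$ for each of them. An \emph{$X_\mu$-slice} of a tensor is a vector in $W^{\otimes\ell}$ obtained by fixing the bits at all positions outside $X_\mu$. Let $Y\subseteq W^{\otimes\ell}$ be the span of all $X_\mu$-slices of $Ey$, for all good $\mu$. We will show that $\dim Y<k/2$.

For a good $\mu$, let $a_f\cdots a_g$ be the shortest subproduct whose data positions cover $H_\mu$. Its degree is at most $2\ell/L+2h$. The rule for multiplying matrices gives
\[y=\sum_{\alpha,\beta=1}^ny^-_\alpha\otimes y_{\alpha\beta}\otimes y^+_\beta,\]
where $y_{\alpha\beta}$ is the part of the $(\alpha,\beta)$-entry of this subproduct with the relevant substring of $\sigma$ as its symbols. Let $E'$ be the edit that agrees with $E$ on $H_\mu$ and is the identity elsewhere. Since $E$ is a tensor product, each $X_\mu$-slice of $Ey$ is a linear combination of $X_\mu$-slices of the tensors $E'y_{\alpha\beta}$. A non-zero slice of the latter kind is determined by the following information.
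\begin{itemize}
\item The sequence $a_f,\dots,a_g$ and the substring of $\sigma$. There are at most $2(2dc)^{2\ell/L+2h}$ possibilities.
\item The indices $\alpha,\beta$, the number of positions of the subproduct preceding $H_\mu$, and the bits fixed at its positions outside $H_\mu$. There are at most $2hL$ such positions, so the number of possibilities is bounded independently of $J$.
\item The length of $H_\mu$, the support of $E'$ inside it and, for each position of the support, the matrix unit and whether the position belongs to $X_\mu$.
\end{itemize}
The bits fixed in $H_\mu\setminus X_\mu$ need not be recorded, as they are forced by the matrix units. The number of possibilities in the last item is at most
\[2\ell\sum_{i\le\xi\ell}\binom{2\ell}{i}8^i\le2\ell\,\xi^{-\xi\ell}\sum_i\binom{2\ell}{i}(8\xi)^i=2\ell\,\xi^{-\xi\ell}(1+8\xi)^{2\ell}.\]

This description does not involve $\mu$ itself. So \eqref{eq:choice} yields $\dim Y\le C\ell\,2^{\ell/2}$, where $C$ depends only on $n$, $h$, $d$ and $j_0$. Choose $J$ so that this bound is less than $2^{\ell-1}=k/2$.

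Now $Ey$ is a linear combination of tensors which have a vector from $Y$ in each good factor $W^{\otimes X_\mu}$. There are more than $\dim Y$ good factors, and $\Phi$ is alternating in them. Therefore $\Phi(Ey)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebras}]
The algebra $R=R(j_0)$ has a presentation of the required form, and it is infinite dimensional by Corollary \ref{cor:infinite}. Given $d^e$ matrices from $M_n(R_{\ge e})$, let $\mathcal A$ be the set of their non-zero homogeneous components. It contains no matrices of degree less than $e$, and at most $d^e\le d^{e'}$ matrices of each degree $e'\ge e$. Now apply Proposition~\ref{prop:nil}.
\end{proof}

\section{The group $K_2(R)$}\label{sec:K2}

From now on $\K=\Fp$. We first show that an element of $K_2(R(j))$ which vanishes in a certain finite quotient can be recovered from its image at the next level.

\begin{lemma}\label{lem:transfer}
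Let $j\ge j_*$, $R=R(j)$ and $N=N_j$. There are a homomorphism $\theta_j:R\to M_s(R(j+1))$ and integers $0\le\omega_1,\dots,\omega_s<2N$ such that the following hold.
\begin{itemize}
\item[(i)] If $x\in R_m$, then $\theta_j(x)_{bb'}$ is homogeneous of degree $(\omega_b+m-\omega_{b'})/N$. It is zero unless this number is a non-negative integer.
\item[(ii)] If $z\in K_2(R)$ has trivial image in $K_2(R/R_{\ge12N})$, then $z=\iota_*(\theta_j)_*(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the notation of Proposition \ref{prop:structure}. Let $\mathrm{pr}:R\to\bigoplus_bSv_b$ be the linear projection that fixes $1$ and the paths starting at $0$, and annihilates all other paths. The formula $y\cdot x=\mathrm{pr}(yx)$ defines a right action of $R$ on the free left $S$-module $\bigoplus_bSv_b$, and this action commutes with that of $S$. Hence the equations
\[\mathrm{pr}(v_bx)=\sum_{b'}\tau(x)_{bb'}v_{b'}\]
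define a homomorphism $\tau:R\to M_s(S)$. Let $\theta_j$ be obtained by applying $\pi$ to the entries of $\tau$, and let $\omega_b$ be the length of $v_b$. Claim (i) is then clear.

Put $\fa=R_{\ge6N}$, so that $\fa^2=R_{\ge12N}$. Let $\mathbf u$ be the row $(u_1,\dots,u_r)$, and let $\mathbf v$ be the column with entries $v_1,\dots,v_s$. Each $x\in\fa$ can be written uniquely as
\[x=\mathbf u\,\psi(x)\,\mathbf v,\]
where $\psi(x)$ is an $r\times s$ matrix over $S$. By comparing degrees, its entries are combinations of products of at least two blocks.

Write $\mathbf{vu}=\Pi+\Delta+\Delta'$. Here $\Delta$ consists of the entries $v_1u_a=u_a$ with $a>1$, the matrix $\Delta'$ consists of the entries $v_bu_1=v_b$ with $b>1$, and $\Pi$ consists of the remaining entries. By Proposition \ref{prop:structure}.(iii), $\Pi$ is a matrix over $S$. Since the endpoints do not match,
\begin{equation}\label{eq:annihilate}
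\psi(x)\Delta=0\quad\text{and}\quad\Delta'\psi(x)=0\quad\text{for all }x\in\fa.
\end{equation}
It follows that $\psi(xy)=\psi(x)Y\psi(y)$ for each $Y\in\{\mathbf{vu},\,\Pi+\Delta,\,\Pi\}$. Also, applying $\mathrm{pr}$ to the equality $\mathbf vx=(\Pi+\Delta)\psi(x)\mathbf v$ gives $\tau(x)=\Pi\psi(x)$ for $x\in\fa$.

Three applications of Lemma \ref{lem:swap}, together with \eqref{eq:annihilate}, now show that
\[(\mathbf u\psi)\mathbf v\ \sim\ \mathbf v(\mathbf u\psi)=(\Pi+\Delta)\psi\ \sim\ \psi(\Pi+\Delta)=\psi\Pi\ \sim\ \Pi\psi.\]
The first of these homomorphisms is the inclusion $\fa\to R$. The last is the restriction of $\tau$ to $\fa$, which coincides with that of $\iota\theta_j$ by Proposition \ref{prop:structure}.(i). Thus $\iota_*(\theta_j)_*$ is the identity on the image of $K_2(\Fp\oplus\fa)$, and (ii) follows from Lemma \ref{lem:square}.
\end{proof}

\begin{prop}\label{prop:K2}
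Let $R=R(j)$, where $j\ge j_*$. Then $K_2(R)$ is a $p$-group, and each of its non-trivial elements has non-trivial image in $K_2(R/R_{\ge m})$ for some $m$.
\end{prop}

\begin{proof}
Take $z_j\in K_2(R)$, and define $z_{i+1}=(\theta_i)_*(z_i)\in K_2(R(i+1))$ for $i\ge j$. For $J>j$, the element $z_J$ is the image of $z_j$ under the composite homomorphism from $R$ to a matrix algebra over $R(J)$. The rows of these matrices are indexed by tuples $(b_j,\dots,b_{J-1})$. Assign to such a tuple the number
\[\omega_{b_j}+N_j\,\omega_{b_{j+1}}+N_jN_{j+1}\,\omega_{b_{j+2}}+\dots\pmod D,\]
where $D=N_j\cdots N_{J-1}$ and $\omega_{b_i}$ is taken at level $i$. By Lemma \ref{lem:transfer}.(i), the hypothesis of Lemma~\ref{lem:cyclic} is satisfied. So $z_J$ is trivial for some $J$.

Suppose that $z_{i+1}$ has $p$-power order. By Lemma \ref{lem:finite}, there is a power $q$ of $p$ such that $z_i^q$ has trivial image in $K_2(R(i)/R(i)_{\ge12N_i})$. Lemma \ref{lem:transfer}.(ii) gives $z_i^q=\iota_*(z_{i+1})^q$, so $z_i$ has $p$-power order as well. Downward induction from $i=J$ proves the first claim.

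Now suppose that $z_j$ has trivial image in $K_2(R/R_{\ge m})$ for all $m$. By Lemma~\ref{lem:transfer}.(i), $\theta_i$ maps $R(i)_{\ge(m+2)N_i}$ to matrices over $R(i+1)_{\ge m}$. So every $z_i$ has trivial image in all the groups $K_2(R(i)/R(i)_{\ge m})$. Hence $z_i=\iota_*(z_{i+1})$ for all $i$, by Lemma \ref{lem:transfer}.(ii). Since $z_J$ is trivial, so is $z_j$.
\end{proof}

\section{Finitely presented $p$-groups and fibre products}\label{sec:groups}

We are now ready to prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Let $R=R(j_0)$ be the algebra over $\Fp$ constructed in the proof of Theorem \ref{thm:algebras}. It is a finitely presented ring, and it is local because $R_{\ge1}$ is nil. By Lemma \ref{lem:known}, the group $\St_5(R)$ is finitely presented, has property (T) and embeds in $\St(R)$. In particular, the kernel $Z$ of $\St_5(R)\to\GL_5(R)$ is a central subgroup contained in $K_2(R)$. It is a $p$-group by Proposition \ref{prop:K2}.

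For $e\in\N$ define
\[P_e=\ker\bigl(\St_5(R)\to\St_5(R/R_{\ge e})\bigr),\]
and put $P=P_1$. These normal subgroups have finite index by Lemma \ref{lem:finite}, so $P$ is finitely presented and has property (T). It is infinite, since it contains $x_{12}(y)$ for all $y\in R_{\ge1}$.

An element of $\bigcap_eP_e$ has trivial matrix. So it belongs to $K_2(R)$, and its image in every $K_2(R/R_{\ge e})$ is trivial. By Proposition \ref{prop:K2}, $\bigcap_eP_e=\{1\}$, and $P$ is residually finite.

Finally, let $H$ be generated by $d^e$ elements of $P_e$. Their matrices have the form $1+X$, where $X\in M_5(R_{\ge e})$. By Theorem \ref{thm:algebras}, these matrices $X$ generate a nilpotent, and hence finite, algebra $\mathfrak n$. Thus $H/(H\cap Z)$ embeds in the finite $p$-group $1+\mathfrak n$. The subgroup $H\cap Z$ has finite index in $H$, so it is a finitely generated abelian $p$-group. Therefore $H$ is a finite $p$-group. Applying this to the cyclic subgroups of $P_1$ shows that $P$ is a $p$-group.
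\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fibre}]
Let $P$ be given by Theorem \ref{thm:groups}. Choose an epimorphism $\varphi:F\to P$ from a non-abelian free group of finite rank, and let
\[G=\{(f_1,f_2)\in F\times F\mid\varphi(f_1)=\varphi(f_2)\}\]
be the corresponding fibre product. It is a full subdirect product, because $\ker\varphi\ne\{1\}$. It has infinite index and is finitely generated, because $P$ is infinite and finitely presented (see \cite[Lemmas 2.1 and 2.2]{Min}). Since $P$ is a residually finite $p$-group, $G$ is $p$-conjugacy separable by \cite[Cor.~1.7]{Min}.

A $d$-generated subgroup $H\leqslant F\times F$ has finite image in $P\times P$. The kernel of $F\times F\to P\times P$ is contained in $G$, so $|H:H\cap G|<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Engel}]
Take $d=2$ in Theorem \ref{thm:groups}. Any two elements of $P$ generate a finite $p$-group, so $P$ is Engel. It is not nilpotent, since a finitely generated periodic nilpotent group is finite.
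\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Tarski}]
The group $P$ from Theorem \ref{thm:groups} is infinite and has property (T), so it is not amenable. The translating elements of a paradoxical decomposition generate a non-amenable subgroup (see \cite{EGS}). Hence every paradoxical decomposition of $P$ has more than $d$ pieces.
\end{proof}

\end{document}
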